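\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,hypertexnames=false]{hyperref}

\theoremstyle{plain}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{MainCorollary}{Corollary}[MainTheorem]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{problem*}{Problem}
\newtheorem*{setup}{Setup}
\newtheorem*{notation}{Notation}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newenvironment{proofclaim}{\begin{proof}[Proof of Claim]}{\end{proof}}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\area}{area}
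\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title[Abstract rotation groups and zero entropy]{Abstract rotation groups and recognition of zero-entropy actions on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a group of smooth area-preserving diffeomorphisms of the $2$-sphere, all of zero topological entropy, is smoothly conjugate to a group of rotations unless it embeds in $\Orth_2(\R)$ or preserves a nonconstant continuous function. We use this to settle a question of Hurtado, Kocsard, and Rodr\'iguez Hertz on groups without hyperbolic fixed points. The answer is yes for topologically transitive groups, and we construct a free group showing that it is no in general.

The proof first recognizes the group as a rotation group from abstract properties of its axes and angles, with no linear structure available, and then recognizes the action.
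\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Euler, a nontrivial rotation of the sphere fixes exactly two points, and little more than this goes into Klein's list of the finite rotation groups. For an infinite group of diffeomorphisms, it is much less clear how far such elementwise information goes. Anosov and Katok~\cite{AK70} found smooth area-preserving diffeomorphisms of the sphere with only two periodic points and yet with dense orbits, so even a cyclic group need not be conjugate to a group of rotations. We show that, among area-preserving groups with a dense orbit, this phenomenon is essentially confined to abelian ones.

Let $\omega$ be the round area form on $S^2$ of total area $1$, and let $\cD$ be the group of $C^\infty$ diffeomorphisms preserving $\omega$. A subgroup of $\cD$ is \emph{elliptic} if none of its elements has a hyperbolic fixed point. Hurtado, Kocsard, and Rodr\'iguez Hertz proved that derivatives grow subexponentially in finitely generated elliptic groups, and they asked the following.

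\begin{problem*}[{\cite[Question~3.1]{HKR20}}]
Is every elliptic subgroup of $\cD$ either solvable or conjugate to a subgroup of $\SO_3(\R)$?
\end{problem*}

Our approach comes from McEnerney and Wiscons~\cite{MW24}. They dispense with the vector space on which a rotation group acts and keep only the behavior of axes: centralizers of distinct axes meet trivially, and an element normalizing an axis centralizes or inverts it. They identify a finite group from these data, and afterwards, for the icosahedral group, they recover the module. We take the same two steps for infinite groups. Counting is no longer available, so we record angles as well as axes and use the intermediate value theorem in its place.

It is convenient to axiomatize the double cover of a rotation group. For $t\in\R$, write $\|t\|$ for the distance from $t$ to $2\Z$.

\begin{definition*}
An \textbf{angle group} is a group $\Gamma$ with a central involution $z$ and a function $\theta\colon\Gamma\to[0,1]$ such that for all $g,h\in\Gamma$ and $j,k\in\Z$:
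\begin{enumerate}
\item $\theta(g)=0$ if and only if $g=1$;
\item $\theta(hgh^{-1})=\theta(g)$ and $\theta(gh)\le\theta(g)+\theta(h)$;
\item $\theta(z^jg^k)=\|j+k\theta(g)\|$.
\end{enumerate}
It is \textbf{discrete} if $\theta$ is bounded away from $0$ on $\Gamma\setminus\{1\}$.
\end{definition*}

The model is $\SU(2)$, with $z=-1$ and $e^{\pm i\pi\theta(g)}$ the eigenvalues of $g$.

\begin{remark*}
Suppose each nontrivial element $g$ of $G\le\cD$ has exactly two fixed points $P_g,Q_g$. Then the permutation module $\Z[S^2]$, with axes $A_g=\Z(P_g-Q_g)$, is a 3D-rotation module in the sense of~\cite{MW24}. We will see that the double cover of such a $G$ is an angle group, with the triangle inequality supplied by Floer theory.
\end{remark*}

\subsection{Results}

The first theorem identifies the group.

\begin{MainTheorem}\label{thm.group}
If $\Gamma$ is a nondiscrete angle group, then $\Gamma/\langle z\rangle$ embeds in $\SO_3(\R)$ in such a way that each $g\in\Gamma$ becomes a rotation through $2\pi\theta(g)$.
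\end{MainTheorem}

The second, which is our main result, identifies the action. It does not require finite generation.

\begin{MainTheorem}\label{thm.action}
Let $G\le\cD$, and assume that every element of $G$ has zero topological entropy. Then at least one of the following holds:
\begin{enumerate}
\item $G$ is conjugate by a $C^\infty$ diffeomorphism to a subgroup of $\SO_3(\R)$;
\item $G$ is isomorphic to a subgroup of $\Orth_2(\R)$;
\item $G$ preserves a nonconstant continuous function $S^2\to\R$.
\end{enumerate}
\end{MainTheorem}

Elements of elliptic groups have zero entropy, so we obtain a positive answer to the problem whenever the third alternative is excluded.

\begin{MainCorollary}\label{cor.elliptic}
Let $G\le\cD$ be elliptic. If $G$ has a dense orbit, or more generally preserves no nonconstant continuous function, then $G$ has an abelian subgroup of index at most $2$ or is smoothly conjugate to a subgroup of $\SO_3(\R)$.
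\end{MainCorollary}

For groups with Euler's property, the third alternative is not needed. This gives an analog for the sphere of the theorems of H\"older and Denjoy on free actions on the circle.

\begin{MainCorollary}\label{cor.Euler}
If no nontrivial element of $G\le\cD$ fixes three points, then $G$ is isomorphic to a subgroup of $\Orth_2(\R)$ or smoothly conjugate to a subgroup of $\SO_3(\R)$.
\end{MainCorollary}

Theorem~\ref{thm.action} can also be used to produce entropy.

\begin{MainCorollary}\label{cor.entropy}
Let $f,g\in\cD$. If $f$ has a dense orbit and $gfg^{-1}\notin\{f,f^{-1}\}$, then some element of $\langle f,g\rangle$ has positive topological entropy.
\end{MainCorollary}

The Anosov--Katok examples show that the second alternative of Theorem~\ref{thm.action} is necessary. So is the third, and without a hypothesis as in Corollary~\ref{cor.elliptic}, the problem has a negative answer.

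\begin{MainTheorem}\label{thm.example}
There is an elliptic subgroup of $\cD$ that is free of rank $2$ and is not topologically conjugate to a subgroup of $\SO_3(\R)$.
\end{MainTheorem}

Let us compare with earlier work. The paper~\cite{HKR20} treats finitely generated groups of bounded exponent, and we use its results. Franks and Handel~\cite{FH12} and Le Calvez and Tal~\cite{LT22} describe a single map of zero entropy, and~\cite{FH13} applies this description to centralizers and solvable groups. The closest linearization theorem we know is that of Dolgopyat and Krikorian~\cite{DK07}, extended by DeWitt~\cite{DeW24}. It assumes only that Lyapunov exponents vanish, but it is local: the generators must be close to rotations generating a dense subgroup. In Theorem~\ref{thm.action}, no rotations are given in advance and nothing is assumed to be small.

\subsection{Questions}

Three directions are left open by our methods.

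\begin{question}
Does Corollary~\ref{cor.Euler} hold for area-preserving homeomorphisms, with semiconjugacy in place of conjugacy?
\end{question}

\begin{question}
In the third case of Theorem~\ref{thm.action}, must $G$ have a finite orbit?
\end{question}

\begin{question}
Does every group of Hamiltonian pseudo-rotations of $\mathbb{CP}^n$ embed in $\mathrm{PU}(n+1)$?
\end{question}

\section{Classification of the nondiscrete angle groups}

The main point of Theorem~\ref{thm.group} is compactness. We obtain it by showing that any two half-turns are linked through a bounded number of perpendicular axes. This use of involutions is familiar from the abstract theory of $\SO_3$; see~\cite{DW20}.

An angle group $\Gamma$ carries the bi-invariant metric $\theta(g^{-1}h)$, and $\theta(zg)=1-\theta(g)$. In particular, $z$ is the only element with $\theta=1$ and is the only involution. Also,
\[\Sigma:=\{g\in\Gamma\mid\theta(g)=\tfrac12\}=\{g\in\Gamma\mid g^2=z\}.\]
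A \emph{circle} is the image $C$ of an isometric homomorphism $c\colon\R/2\Z\to\Gamma$. Necessarily $c(1)=z$, and we call $c(\frac12)\in\Sigma$ a \emph{half-turn} of $C$. Circles will play the role of the centralizers of axes.

\subsection{Circles}

\begin{lemma}\label{lem.ultra}
Every nondiscrete angle group embeds isometrically in a complete angle group containing a circle.
\end{lemma}
\begin{proof}
Take the metric ultrapower along a nonprincipal ultrafilter on $\mathbb N$. That is, extend $\theta$ to sequences by taking ultralimits, and factor out the normal subgroup on which it vanishes. The result is complete, and the axioms pass to limits. If $g_n\ne1$ and $\theta(g_n)\to0$, let $c(t)$ be the class of the sequence $g_n^{\lfloor t/\theta(g_n)\rfloor}$. Then $c$ is a homomorphism and $\theta(c(t))=\|t\|$.
\end{proof}

We may therefore work as follows for the rest of the section.

\begin{setup}
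Let $\Gamma$ be a complete angle group, $C$ a circle with parametrization $c$, and $u=c(\frac12)$.
\end{setup}

If $\theta(x)$ is irrational, then $k\theta(x)\mapsto x^k$ is an isometric homomorphism on a dense subgroup of $\R/2\Z$. By completeness, the closure of $\langle x\rangle$ is then a circle.

\begin{lemma}\label{lem.circle}
Let $D$ be a circle with half-turn $w$. Then $\Gamma=\Sigma D$ and $C_\Gamma(w)=D$. Moreover, $|N_\Gamma(D):D|\le2$, and the following are equivalent for $g\in\Gamma$: $g$ inverts $w$; $g$ inverts $D$; $g\in N_\Gamma(D)\setminus D$.
\end{lemma}
\begin{proof}
Let $d$ parametrize $D$, and let $g\in\Gamma$. As $t$ runs from $0$ to $1$, the value $\theta(gd(t))$ moves continuously from $\theta(g)$ to $1-\theta(g)$. So some $v=gd(t)$ lies in $\Sigma$, and $\Gamma=\Sigma D$. If $g$ centralizes $w$, then so does $v$, and $(vw^{-1})^2=1$. Thus $v\in\{w,zw\}$, and $g\in D$.

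The rest follows because $D=C_\Gamma(w)=C_\Gamma(w^{-1})$ and the only isometric automorphisms of $\R/2\Z$ are $\pm1$.
\end{proof}

\begin{lemma}\label{lem.perp}
Any two circles inverted by $u$ are conjugate under $C$. If $v\in\Sigma$ and $\theta(uv)$ is irrational, then $uv$ lies on such a circle.
\end{lemma}
\begin{proof}
Suppose $u$ inverts a circle with half-turn $w$. Then $uw=zwu$, so $w$ inverts $u$, and $w\in N_\Gamma(C)\setminus C$. If $w'$ arises in the same way from a second circle, then for some $t$ we have $w'=c(t)w=c(t/2)\,w\,c(-t/2)$. The two circles are the centralizers of $w$ and $w'$, so they are conjugate under $C$.

For $v\in\Sigma$, we have $u(uv)u^{-1}=vu=(uv)^{-1}$, so $u$ inverts the closure of $\langle uv\rangle$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.group}}

\begin{proof}[Proof of Theorem~\ref{thm.group}]
By Lemma~\ref{lem.ultra}, it suffices to treat $\Gamma$ as in the setup.

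\begin{claim}
$\Gamma$ is compact.
\end{claim}
\begin{proofclaim}
By Lemma~\ref{lem.circle}, $N_\Gamma(C)$ is compact, so we may assume that $C$ has a conjugate $C'\ne C$. Let $c'$ parametrize $C'$. The function $t\mapsto\theta(u\,c'(t)uc'(-t))$ takes the value $1$ exactly when $c'(t)$ centralizes $u$. This holds for $t=0$ but not for all $t$, so the function takes an irrational value. By Lemma~\ref{lem.perp}, $u$ inverts some circle $D$, parametrized by $d$, say. Let $K$ be the union of the $C$-conjugates of $D$. It is compact, and it contains $uv$ whenever $v\in\Sigma$ and $\theta(uv)$ is irrational.

Now let $v\in\Sigma$ be arbitrary. If $\theta(uv)=\frac12$, then $(uv)^2=z$, so $v$ inverts $u$ and lies in $N_\Gamma(C)$. Otherwise, set $v_t=d(t)vd(-t)$. As $u$ inverts $D$,
\[\theta(uv_t)=\theta(d(-t)ud(t)v)=\theta(ud(2t)v).\]
This takes the distinct values $\theta(uv)$ and $1-\theta(uv)$ at $t=0$ and $t=\frac12$, so it is irrational for some $t$. Hence $v$ is $D$-conjugate to an element of $u^{-1}K$. We conclude that $\Sigma$ lies in a compact set, and then so does $\Gamma=\Sigma C$.
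\end{proofclaim}

Every nontrivial element has a power with $\theta\ge\frac12$, so $\Gamma$ has no small subgroups. By the Peter--Weyl theorem, it is a compact Lie group. The self-centralizing circle $C$ is a maximal torus of $\Gamma^\circ$, and there is only one involution, so $\Gamma^\circ$ is $C$ or is isomorphic to $\SU(2)$.

Suppose $\Gamma^\circ=C$. By Lemma~\ref{lem.circle}, either $\Gamma=C$ or $\Gamma=C\cup vC$ for some $v\in\Sigma$ inverting $C$, in which case $vC\subseteq\Sigma$. Send $c(t)$ to the rotation through $2\pi t$ about a fixed axis, and $v$ to the rotation through $\pi$ about a perpendicular axis. This gives the desired embedding.

Suppose $\Gamma^\circ\cong\SU(2)$. Conjugacy of maximal tori gives $\Gamma=\Gamma^\circ N_\Gamma(C)$. As $C$ already has index $2$ in its normalizer in $\Gamma^\circ$, we get $\Gamma=\Gamma^\circ$. Every element is now conjugate to some $c(t)$ with $t\in[0,1]$, and the image of $c(t)$ in $\SO_3(\R)$ is a rotation through $2\pi t$.
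\end{proof}\setcounter{claim}{0}

\section{Recognition of rotation actions}

Here we prove Theorem~\ref{thm.action}. Background is collected in \S\S~\ref{s.background}, and the plan is laid out in \S\S~\ref{s.setup}. The three ingredients occupy \S\S~\ref{s.twists}--\ref{s.bounds} and are combined in \S\S~\ref{s.proof}.

\subsection{Rotation numbers and spectral invariants}\label{s.background}

By theorems of Smale and Moser, the inclusion $\SO_3(\R)\to\cD$ is a homotopy equivalence. Thus the universal cover $\widetilde\cD$ is a central extension of $\cD$ by a group $\langle z\rangle$ of order $2$. Let $r_t\in\widetilde\cD$ be the class of the isotopy making $t$ turns about the vertical axis, so $r_1=z$. Every smooth isotopy in $\cD$ is Hamiltonian.

Let $P,Q$ be distinct fixed points of $f\in\cD$. The group $\cD$ is transitive on the simply connected space of ordered pairs of distinct points. So we may choose area-preserving coordinates in which $P$ and $Q$ are the north and south poles, and there is an isotopy from $\id$ to $f$ in $\cD$ fixing both points. Blowing up $P$ and $Q$ to circles of tangent directions gives a closed annulus, to which the isotopy extends. Let $\Delta_n(x)$ be the total change of longitude, measured in turns, along the trajectory of $x$ under the $n$-fold iterated isotopy.

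If $f$ has zero entropy, then so does its extension to the annulus, by the variational principle. The extension has no wandering points, so the following applies.

\begin{fact}[{\cite{FH12}; see also \cite[Theorem~A]{LT22}}]\label{fact.rotation}
For a homeomorphism of the closed annulus that is isotopic to the identity and has zero entropy and no wandering points, the rotation number of a given lift exists at every point and is a continuous function of the point.
\end{fact}

Thus $\rho=\lim\Delta_n/n$ exists and is continuous. It is constant on each boundary circle, so we view it as an $f$-invariant continuous function on $S^2$ and call it the \emph{rotation function} of $(f,P,Q)$. Changing the isotopy adds an integer to $\rho$. The convergence is uniform, since $\Delta_1-\rho$ is continuous on the annulus and has integral zero for every invariant probability measure. In particular, $f^k$ has rotation function $k\rho$ for all $k\in\Z$.

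If $H_t$ generates the isotopy, then the velocity of the longitude is, up to sign, the derivative of $H_t$ with respect to normalized height. Integrating gives
\begin{equation}\label{eq.flux}
\int_{S^2}\rho\,\omega=\int_{S^2}\Delta_1\,\omega=\pm\int_0^1\bigl(H_t(P)-H_t(Q)\bigr)\,dt,
\end{equation}
where the sign depends only on conventions.

We next recall what we need from Floer theory; no sign conventions will matter. A \emph{capped orbit} of a Hamiltonian $H$ is a $1$-periodic orbit together with a homotopy class of spanning discs. It has an action and, if nondegenerate, a Conley--Zehnder index. Changing the cap by a generator of $\pi_2(S^2)$ changes these by $\pm1$ and $\pm4$, respectively. Modulo $\Z$, the difference of the actions of two fixed points depends only on the time-one map. The Hamiltonian $\overline H$ of the inverse isotopy has the opposite actions. Let $c(H)$ be the Oh--Schwarz spectral invariant of the fundamental class.

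\begin{fact}[{\cite{Oh05,EP03}; see the summary in \cite[\S~1.1]{Se13}}]\label{fact.spectral}
The number $\theta(g)=c(H)+c(\overline H)$ depends only on the element $g\in\widetilde\cD$ generated by $H$, and the following hold.
\begin{enumerate}
\item\label{i.norm} $\theta$ is nonnegative, subadditive, and invariant under inversion and conjugation.
\item\label{i.spec} $c(H)$ is the action of a capped orbit. If $H$ is nondegenerate, this orbit can be chosen to have a certain odd index that does not depend on $H$.
\item\label{i.rot} $\theta(r_t)=t$ for $0\le t\le1$, so $\theta(r_t)=\|t\|$ for all $t$.
\item\label{i.half} For $f\in\cD$, let $\gamma(f)$ be the minimum of $\theta$ on the two lifts of $f$. If $f\ne\id$, then $0<\gamma(f)\le\frac12$.
\end{enumerate}
\end{fact}

The upper bound in~\eqref{i.half} is the case $n=1$ of the bound $n/(n+1)$ for $\mathbb{CP}^n$; see~\cite{KS21}.

\begin{fact}[\cite{JS24}]\label{fact.Holder}
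There is a constant $C$ such that, for all $f\in\cD$,
\[d_{C^0}(f,\id)\le C\gamma(f)^{1/2}\sup|Df|.\]
\end{fact}

Finally, we need two facts about entropy and two about groups.

\begin{fact}[\cite{Ka80,Yo87}]\label{fact.entropy}
Let $f\in\cD$. If $f$ has positive entropy, then it has infinitely many hyperbolic periodic points. If the length of $f^n\beta$ grows exponentially for some smooth path $\beta$, then $f$ has positive entropy.
\end{fact}

\begin{fact}[{\cite[Theorem~1.3 and Lemma~3.2]{HKR20}}]\label{fact.HKR}
Let $F\le\cD$ be finitely generated.
\begin{enumerate}
\item\label{i.exponent} If $F$ has finite exponent, then $F$ is finite.
\item\label{i.subexp} If $F$ is elliptic, then for each $k$, the $C^k$ norms of the elements of word length at most $L$ are bounded by $e^{o(L)}$.
\end{enumerate}
\end{fact}

\subsection{Setup and strategy}\label{s.setup}

The following is in force until the end of the section.

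\begin{setup}
Let $G\le\cD$ be a group whose elements all have zero entropy. We call $G$ \emph{twisted} if some $(f,P,Q)$ with $f\in G$ has a nonconstant rotation function, and \emph{untwisted} otherwise.
\end{setup}

A nonconstant rotation function gives a band across which $f$ shears. Two such bands cannot cross without creating entropy, and this will force a twisted group to preserve a function. In an untwisted group, we show that each nontrivial element has a single axis and that $\theta$ computes its angle. Theorem~\ref{thm.group} then embeds $G$ in $\SO_3(\R)$. If the image is dense, we use iterated commutators to approximate every rotation by elements of $G$ with uniformly bounded derivatives. It follows that $G$ has compact closure in $\cD$.

\subsection{Twisted groups}\label{s.twists}

Our goal here is the following.

\begin{proposition}\label{prop.twisted}
If $G$ is twisted, then it preserves a nonconstant continuous function.
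\end{proposition}

A \emph{band} for $(f,P,Q)$ is a pair $(U,V)$ of disjoint, connected, $f$-invariant open sets, with $P\in U$ and $Q\in V$, such that $\rho$ is constant on $\partial U$ and on $\partial V$, with different values. Note that $U$ and $V$ then have disjoint closures.

\begin{lemma}\label{lem.bands}
If $G$ is twisted, then there are $(f,P,Q)$ with $f\in G$ and a continuous surjection $m\colon S^2\to[a,b]$, with $a<b$, such that $(\{m<s\},\{m>t\})$ is a band for $(f,P,Q)$ whenever $a<s<t<b$.
\end{lemma}
\begin{proof}
Choose $(f,P,Q)$ with $\rho$ nonconstant. Replacing $f$ by $f^{-1}$ if needed, we may assume that $a:=\rho(P)$ is less than $b:=\max\rho$. Let $A=S^2\setminus\{P,Q\}$ and $a<t<b$.

We first show that $A\cap\{\rho>t\}$ contains a loop that is essential in $A$. Let $W$ be a component of this nonempty open set. As $f$ preserves area, $f^jW=W$ for some $j\ge1$. If $W$ contains no essential loop, then it lifts homeomorphically to the universal cover of $A$, and the lift of $f^j$ takes a lift of $W$ to its translate by some integer $i$. Then $\rho=i/j$ at the $f^j$-recurrent points of $W$, which are dense in $W$. So $\rho$ is constant on $\overline W$. This is impossible, since $\rho>t$ on $W$ and $\rho=t$ on the nonempty set $A\cap\partial W$.

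Let $D_t$ be the component of $\{\rho<t\}$ containing $P$. The loop just found separates $P$ from $Q$, so $Q\notin\overline{D_t}$. Let $E_t$ be the component of $S^2\setminus\overline{D_t}$ containing $Q$. Then $E_t$ is $f$-invariant, its complement is connected, and $\rho=t$ on $\partial E_t\subseteq\partial D_t$. For $s<t$, we have $\overline{D_s}\subseteq D_t$ and hence $\overline{E_t}\subseteq E_s$. Define
\[m(x)=\sup\bigl(\{a\}\cup\{t\in(a,b)\mid x\in E_t\}\bigr).\]
As in Urysohn's lemma, $m$ is continuous. It is $f$-invariant, with $m(P)=a$ and $m(Q)=b$. The sets $\{m>t\}=\bigcup_{s>t}E_s$ and $\{m<t\}=\bigcup_{s<t}(S^2\setminus E_s)$ are connected.

If $x$ lies on the boundary of one of these two sets, then $m(x)=t$, and every disc about $x$ meets $\partial E_s$ for values of $s$ arbitrarily close to $t$. Thus $\rho(x)=t$, and the lemma follows.
\end{proof}

The next lemma is a version of the usual argument for linked twist maps (cf.~\cite{De78}) that needs no regularity of the bands.

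\begin{lemma}\label{lem.cross}
Let $(U,V)$ and $(U',V')$ be bands for $(f,P,Q)$ and $(f',P',Q')$, where $f,f'\in G$. Then one of $U,V$ is disjoint from one of $U',V'$.
\end{lemma}
\begin{proof}
Suppose not. Let $K=S^2\setminus(U\cup V)$ and $K'=S^2\setminus(U'\cup V')$. Call a path in $K\cap K'$ \emph{vertical} if it joins $\partial U$ and $\partial V$, and \emph{horizontal} if it joins $\partial U'$ and $\partial V'$. For a path $\beta$ avoiding $P$ and $Q$, let $w(\beta)$ be the absolute value of the total change of longitude along $\beta$, taken with respect to $(P,Q)$.

The open sets $U\cup U'\cup V$ and $U\cup V'\cup V$ are connected. So they contain simple arcs $\ell_1$ and $\ell_2$, respectively, from $P$ to $Q$, which we take to follow meridians near their endpoints. There is then a constant $C$ such that $w(\beta)\le C$ whenever $\beta$ misses $\ell_1$ or misses $\ell_2$. This has two consequences.
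\begin{itemize}
\item Vertical paths have $w\le C$, as $K\cap K'$ misses $\ell_1$.
\item A path in $K$ with $w>C$ meets both $\ell_1\cap K\subseteq U'$ and $\ell_2\cap K\subseteq V'$, so it has a horizontal subpath. Hence a path in $K$ with $w>2C$ has two nonoverlapping horizontal subpaths.
\end{itemize}
Recall that $\Delta_n/n$ converges uniformly to $\rho$, which has different constant values on $\partial U$ and $\partial V$. So for all large $n$, every vertical $\beta$ satisfies $w(f^n\beta)>2C$. As $K$ is $f$-invariant, $f^n\beta$ has two nonoverlapping horizontal subpaths. By symmetry, for all large $n$, the image under $(f')^n$ of every horizontal path has two nonoverlapping vertical subpaths.

Let $\beta_0$ be a segment of a meridian that lies in $K$ and joins $\partial U$ and $\partial V$. Fix $n$ as above, and so large that also $w(f^n\beta_0)>2C$. Set $h=(f')^nf^n\in G$. For $k\ge1$, the path $h^k\beta_0$ has $4^k$ nonoverlapping vertical subpaths, each of length at least the distance from $\partial U$ to $\partial V$. By Fact~\ref{fact.entropy}, $h$ has positive entropy, a contradiction.
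\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.twisted}]
Take $m$ from Lemma~\ref{lem.bands}, and set $U_t=\{m<t\}$ and $V_t=\{m>t\}$. For $g\in G$ and $a<t<b$, one of $U_t,V_t$ is disjoint from one of $gU_t,gV_t$. Otherwise, for small $\varepsilon$, the band $(U_{t-\varepsilon},V_{t+\varepsilon})$ and its image under $g$, which is a band for $(gfg^{-1},gP,gQ)$, would contradict Lemma~\ref{lem.cross}.

Call $t$ \emph{regular} if $m^{-1}(t)$ has area zero; all but countably many $t$ are regular. As $\area(U_t)$ is strictly increasing, there are regular $t_0<t_1$ in $(a,b)$ such that $\area(U_t)<\frac12$ throughout $[t_0,t_1]$ or $\area(V_t)<\frac12$ throughout $[t_0,t_1]$. The rest of the argument is symmetric, so assume the former.

Let $t\in[t_0,t_1]$ be regular. Then $V_t$ meets $gV_t$, as both have area greater than $\frac12$. If $U_t$ misses $gV_t$, or $V_t$ misses $gU_t$, then one of $U_t,gU_t$ contains the other up to a null set, and they have the same area. Thus $U_t$ and $gU_t$ are either disjoint or equal up to a null set.

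It follows that the stabilizer $G_0$ of $U_{t_0}$ modulo null sets has finite index in $G$. If $g\in G_0$, then $gU_t$ meets $U_t$ for all $t\ge t_0$, so $g$ preserves $U_t$ modulo null sets for all regular $t\in[t_0,t_1]$. Therefore $g$ preserves the nonconstant continuous function $\psi=\min(\max(m,t_0),t_1)$ almost everywhere, hence everywhere.

The elementary symmetric functions of the finitely many $G$-translates of $\psi$ are continuous and $G$-invariant. They are not all constant, since $\psi$ takes infinitely many values.
\end{proof}

\subsection{Untwisted groups}\label{s.untwisted}

We now verify the axioms of an angle group. The computation of $\theta$ is in the spirit of the work of Ginzburg and G\"urel~\cite{GG18} on pseudo-rotations. The idea of reading symplectic triangle inequalities as inequalities between eigenvalues is due to Entov~\cite{En01}.

\begin{proposition}\label{prop.untwisted}
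If $G$ is untwisted, then $G$ is elliptic, and its preimage $\Gamma$ in $\widetilde\cD$ is an angle group with respect to $z$ and $\theta$.
\end{proposition}
\begin{proof}
We begin with the axes.

\begin{claim}\label{cl.axis}
Each nontrivial $f\in G$ has exactly two fixed points, and the corresponding rotation function is a constant not in $\Z$.
\end{claim}
\begin{proofclaim}
By Fact~\ref{fact.spectral}(\ref{i.spec},\ref{i.half}), $\gamma(f)$ is a difference of two actions and is not an integer. These actions therefore belong to distinct fixed points $P,Q$. By~\eqref{eq.flux}, the constant rotation function of $(f,P,Q)$ is congruent to $\pm\gamma(f)$ modulo $\Z$. At a third fixed point, it would take an integer value.
\end{proofclaim}

In particular, a nontrivial $f\in G$ fixes no tangent direction at a fixed point, so its derivative there has no positive eigenvalue. Thus $f$ is nondegenerate. Applying this to $f^2$, we see that $G$ is elliptic.

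\begin{claim}\label{cl.angle}
Suppose $g\in\Gamma$ is represented by an isotopy fixing distinct points $P,Q$, with rotation function equal to the constant $\alpha$. Then $\theta(g)=\|\alpha\|$.
\end{claim}
\begin{proofclaim}
Conjugating, we may take $P,Q$ to be the poles. The linearized isotopies at $P$ and $Q$ have rotation numbers $\alpha$ and $-\alpha$, with respect to the orientation of $S^2$.

Suppose first that the isotopy is a loop. Then $\alpha\in\Z$. Evaluating derivatives on a frame at $P$ identifies $\pi_1(\cD)$ with the fundamental group of the oriented frame bundle, so $g=z^\alpha=r_\alpha$. Now Fact~\ref{fact.spectral}\eqref{i.rot} applies.

Otherwise, Claim~\ref{cl.axis} shows that $\alpha\notin\Z$ and that the only $1$-periodic orbits are the constant ones at $P$ and $Q$. Let $H$ generate the isotopy, and let $H_0$ be an autonomous Hamiltonian generating $r_\alpha$. By~\eqref{eq.flux}, we may add a constant to $H$ so that corresponding capped orbits of $H$ and $H_0$ have the same action. They also have the same index, because a path in $\mathrm{SL}_2(\R)$ with rotation number $\alpha\notin\Z$ has index $2\lfloor\alpha\rfloor+1$, up to a global sign.

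The indices at $P$ and $Q$ fill the two residue classes $\pm(2\lfloor\alpha\rfloor+1)+4\Z$, so there is exactly one capped orbit of each odd index. By Fact~\ref{fact.spectral}\eqref{i.spec}, $c(H)=c(H_0)$. The same argument gives $c(\overline H)=c(\overline{H_0})$. Hence $\theta(g)=\theta(r_\alpha)=\|\alpha\|$.
\end{proofclaim}

Every $g\in\Gamma$ has a representative as in Claim~\ref{cl.angle}, since adding a full turn about $P,Q$ interchanges the two lifts of an element of $G$. Then $z^jg^k$ has a representative with rotation function $j+k\alpha$. As $\alpha\equiv\pm\theta(g)$ modulo $2$, we get
\[\theta(z^jg^k)=\|j+k\alpha\|=\|j+k\theta(g)\|.\]
The other axioms follow from Fact~\ref{fact.spectral}.
\end{proof}\setcounter{claim}{0}

\subsection{Bounding derivatives}\label{s.bounds}

For $R\in\SO_3(\R)$, let $\angle R\in[0,\pi]$ be its angle. Recall that $\angle(R^{-1}R')$ is the distance function of a bi-invariant Riemannian metric.

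\begin{proposition}\label{prop.bounded}
Suppose $G$ is elliptic and $\varphi\colon G\to\SO_3(\R)$ is an injective homomorphism with dense image such that $\angle\varphi(g)=2\pi\gamma(g)$ for all $g\in G$. Then $G$ is bounded in every $C^k$ norm.
\end{proposition}

The proof combines several known devices. Playing a small symplectic norm against slowly growing derivatives goes back to~\cite{Br15,GG18,JS24}, and a pigeonhole argument like ours appears in~\cite{HKR20}. We iterate commutators as in Zassenhaus's lemma and~\cite{Gh93}, and we approximate one scale at a time as in the Solovay--Kitaev algorithm~\cite{DN06}.

\begin{notation}
For a smooth map $u\colon S^2\to\R^3$, let $|u|_k=\sup\bigl(\sum_{j\le k}|\nabla^ju|^2\bigr)^{1/2}$. We view $g\in\cD$ as such a map, so $|g|_k\ge1$, and we set $\delta_k(g)=|g-\id|_k$. For $g\in G$, we write $\angle g$ for $\angle\varphi(g)$, and the axis of $g$ means that of $\varphi(g)$.
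\end{notation}

\begin{fact}[{see \cite[Appendix~A]{Ho76}}]\label{fact.norms}
For $k\ge1$ and $M>0$, there is $C=C(k,M)$ such that for all smooth $u$ and all $g,h\in\cD$:
\begin{enumerate}
\item\label{i.interp} $|u|_k\le C|u|_0^{1/2}|u|_{2k}^{1/2}$;
\item\label{i.tame} $|gh|_k\le C(|g|_k+|h|_k)$ if $|g|_1,|h|_1\le M$;
\item\label{i.product} $|u\circ g|_k\le(1+C\delta_k(g))|u|_k$ if $\delta_k(g)\le M$.
\end{enumerate}
\end{fact}

The last item is just the chain rule: the operator norm of the map induced by $g$ on $k$-jets at a point is a locally Lipschitz function of the $k$-jet of $g$, and it equals $1$ for the identity.

\begin{proof}[Proof of Proposition~\ref{prop.bounded}]
Facts~\ref{fact.Holder} and~\ref{fact.norms}\eqref{i.interp} give constants $C_k\ge1$, for $k\ge1$, such that
\begin{equation}\label{eq.key}
\delta_k(g)\le C_k(\angle g)^{1/4}|g|_{2k}\qquad\text{for all }g\in G.
\end{equation}

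\begin{claim}\label{cl.small}
There are nontrivial $w_L\in G$ such that $\angle w_L\to0$ and $w_L^{\pm1}\to\id$ in the $C^\infty$ topology.
\end{claim}
\begin{proofclaim}
A dense subgroup of $\SO_3(\R)$ is not virtually solvable, so $G$ contains a free group of rank $2$ by the Tits alternative~\cite{Ti72}. Its ball of radius $L$ has at least $3^L$ elements. As $\SO_3(\R)$ has dimension $3$, two of them have images at distance $O(3^{-L/3})$. Their quotient $w_L$ is nontrivial, has length at most $2L$, and satisfies $\angle w_L=O(3^{-L/3})$. Now apply~\eqref{eq.key} and Fact~\ref{fact.HKR}\eqref{i.subexp}.
\end{proofclaim}

Fix $k\ge1$. Also fix a finite set $T\subseteq G$, containing $1$, whose image is $\frac1{10}$-dense in $\SO_3(\R)$. Conjugating by a suitable element of $T$, we can bring any oriented axis within angle $\frac1{10}$ of any other.

\begin{claim}\label{cl.scales}
There are $\varepsilon\in(0,\frac14)$, $M>0$, and $g_0,g_1,\ldots\in G$ such that $\angle g_0=\varepsilon$ and, for all $n\ge0$ and $h\in T$,
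\[\tfrac12\varepsilon\,\angle g_n\le\angle g_{n+1}\le2\varepsilon\,\angle g_n\qquad\text{and}\qquad\delta_k(hg_nh^{-1})\le2^{-n}M.\]
\end{claim}
\begin{proofclaim}
Write $\nu(g)=\max(|g|_{2k},|g^{-1}|_{2k})$. By Fact~\ref{fact.norms}\eqref{i.tame}, there is $K\ge1+|\id|_{2k}$, depending only on $k$, such that
\begin{equation}\label{eq.comm}
\nu([g,a])\le K\max(\nu(g),\nu(a))\quad\text{whenever }\delta_1(g^{\pm1}),\delta_1(a^{\pm1})\le1.
\end{equation}
By Claim~\ref{cl.small}, we can choose $g_0\ne1$ such that $\varepsilon=\angle g_0$ satisfies $C_k(2\varepsilon)^{1/4}K\le\frac12$ and such that $\delta_{2k}(a^{\pm1})\le1$ for every $T$-conjugate $a$ of $g_0$. Given $g_n$, choose such a conjugate $a_n$ whose axis makes an angle $\psi_n$ with that of $g_n$, where $|\psi_n-\frac\pi2|\le\frac1{10}$. Set $g_{n+1}=[g_n,a_n]$. A computation with unit quaternions gives
\[\sin(\tfrac14\angle g_{n+1})=\sin(\tfrac12\angle g_n)\sin(\tfrac12\varepsilon)\sin\psi_n.\]
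This yields the stated bounds on the angles, and so $\angle g_n\le(2\varepsilon)^{n+1}$.

We show by induction that $\nu(g_n)\le K^{n+1}$. This holds for $n=0$. If it holds for $n$, then~\eqref{eq.key} gives
\[\delta_k(g_n^{\pm1})\le C_k\bigl((2\varepsilon)^{1/4}K\bigr)^{n+1}\le2^{-n-1},\]
so~\eqref{eq.comm} applies and $\nu(g_{n+1})\le K^{n+2}$.

Finally, $|hg_nh^{-1}|_{2k}=O(K^{n+1})$ for $h\in T$ by Fact~\ref{fact.norms}\eqref{i.tame}. Another application of~\eqref{eq.key} gives $\delta_k(hg_nh^{-1})=O(2^{-n})$.
\end{proofclaim}

\begin{claim}\label{cl.dense}
Some $C^k$-bounded subset of $G$ has dense image in $\SO_3(\R)$.
\end{claim}
\begin{proofclaim}
Write $\varepsilon_n=\angle g_n$, and suppose $\angle R\ge\varepsilon_n$. Choose a $T$-conjugate $b$ of $g_n$ whose oriented axis is within $\frac1{10}$ of that of $R$. The exponential map of $\SO_3(\R)$ is $1$-Lipschitz, so $\varphi(b)$ is within $\varepsilon_n/10$ of the rotation through $\varepsilon_n$ about the oriented axis of $R$. Therefore
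\[\angle(\varphi(b)^{-1}R)\le\angle R-\tfrac12\varepsilon_n.\]

Starting from an arbitrary $R$, repeat this step with $n=0$ until the remaining angle is less than $\varepsilon_0$, then with $n=1$ until it is less than $\varepsilon_1$, and so on. Since $\varepsilon_0=\varepsilon$ and $\varepsilon_{n-1}\le2\varepsilon_n/\varepsilon$, each value of $n$ is used at most $2\pi/\varepsilon$ times. Thus $R$ is a limit of elements $\varphi(b_1\cdots b_j)$ with $\sum_i\delta_k(b_i)\le4\pi M/\varepsilon$. By Fact~\ref{fact.norms}\eqref{i.product},
\[|b_1\cdots b_j|_k\le e^{4\pi CM/\varepsilon}\,|\id|_k,\]
and this bound is independent of $R$ and $j$.
\end{proofclaim}

Now let $g\in G$. Choose $h_n$ in the set from Claim~\ref{cl.dense} with $\varphi(h_n)\to\varphi(g)$. Then $\gamma(g^{-1}h_n)\to0$, while the first derivatives of $g^{-1}h_n$ remain bounded. By Fact~\ref{fact.Holder}, $h_n\to g$ uniformly, and by the Arzel\`a--Ascoli theorem, the convergence holds in $C^{k-1}$. So $|g|_{k-1}$ is bounded independently of $g$. As $k$ was arbitrary, we are done.
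\end{proof}\setcounter{claim}{0}

\subsection{Proof of Theorem~\ref{thm.action}}\label{s.proof}

\begin{proof}[Proof of Theorem~\ref{thm.action}]
If $G$ is twisted, the third alternative holds by Proposition~\ref{prop.twisted}. We assume $G$ is untwisted and show that one of the first two holds.

Note that any subgroup of $\cD$ with compact closure in the $C^\infty$ topology satisfies the first alternative. Indeed, averaging gives an invariant smooth Riemannian metric, so by uniformization the closure is smoothly conjugate to a compact group of M\"obius transformations. Such a group is conjugate into $\SO_3(\R)$.

Let $\Gamma$ be the angle group from Proposition~\ref{prop.untwisted}. Suppose it is discrete. By the third axiom and Dirichlet's approximation theorem, the orders of the elements of $G$ are bounded by some $N$. By Fact~\ref{fact.HKR}\eqref{i.exponent}, each finitely generated subgroup of $G$ is finite, hence conjugate into $\SO_3(\R)$, hence of order at most $\max(60,2N)$ by Klein's classification. So $G$ is finite, and the first alternative holds.

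Suppose $\Gamma$ is not discrete. Theorem~\ref{thm.group} gives an embedding $\varphi\colon G\to\SO_3(\R)$, and for either lift $\tilde g$ of $g\in G$,
\[\angle\varphi(g)=2\pi\min\bigl(\theta(\tilde g),1-\theta(\tilde g)\bigr)=2\pi\gamma(g).\]
The closure of $\varphi(G)$ is infinite, so it either lies in a copy of $\Orth_2(\R)$ or is all of $\SO_3(\R)$. The former gives the second alternative. In the latter case, $G$ is bounded in every $C^k$ norm by Propositions~\ref{prop.untwisted} and~\ref{prop.bounded}. Being closed under inversion, it then has compact closure in $\cD$, and the first alternative holds.
\end{proof}

\section{The corollaries and the example}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor.elliptic}]
No element of an elliptic group has a hyperbolic periodic point, so all elements have zero entropy by Fact~\ref{fact.entropy}. Now apply Theorem~\ref{thm.action}.
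\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.Euler}]
Each element of $G$ has finite order or has at most two periodic points, so it has zero entropy by Fact~\ref{fact.entropy}. By the proof of Theorem~\ref{thm.action}, it suffices to show that $G$ is untwisted. If $f$ has finite order $n$, then its rotation functions take values in $\frac1n\Z$ and so are constant. If $f$ has a nonconstant rotation function, then by Franks's version of the Poincar\'e--Birkhoff theorem~\cite{Fr88}, every rational number in the interior of the range is attained at a periodic point. So $f$ would have infinite order and infinitely many periodic points, which is excluded.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.entropy}]
Suppose not, and apply Theorem~\ref{thm.action} to $\langle f,g\rangle$. The dense orbit of $f$ excludes the first and third alternatives and shows that $f$ has infinite order. But the only conjugates of an element of infinite order in $\Orth_2(\R)$ are itself and its inverse.
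\end{proof}

\subsection{Proof of Theorem~\ref{thm.example}}

We work in the plane with its standard area form and detect one word at a time using iterated wreath products. Ellipticity is defined as before.

\begin{lemma}\label{lem.word}
Let $F$ be free on a finite set $X$, and let $1\ne w\in F$. Let $D$ be an open round disc, $k\ge1$, and $\varepsilon>0$. Then there is a homomorphism $\sigma$ from $F$ onto an elliptic group of smooth area-preserving diffeomorphisms compactly supported in $D$, such that $\sigma(w)\ne\id$ and $\sigma(x)$ is $\varepsilon$-close to $\id$ in $C^k$ for each $x\in X$.
\end{lemma}
\begin{proof}
We use induction on the length $n$ of $w$. Let $\tau_s$ be a smooth flow, compactly supported in $D$, that rotates each concentric circle rigidly and makes $s$ turns on a smaller concentric disc $D'$. At a fixed point of $\tau_s$, the derivative is a rotation or is unipotent, so it is not hyperbolic.

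Let $x\in X$ occur in $w$. If its exponent sum is nonzero, send $x$ to $\tau_s$ for small $s>0$, and send the other letters to $\id$. Otherwise, $w$ can be rewritten as a word $w'$ of length less than $n$ in the elements $y_i=x^iyx^{-i}$, where $y\in X\setminus\{x\}$ and $|i|\le n$. The word $w'$ is nontrivial in the free group $F'$ on the symbols $y_i$.

Choose $N>2n$ so large that $\tau=\tau_{1/N}$ is $\varepsilon$-close to $\id$. Choose a round disc $B\subseteq D'$ whose $N$ images under $\langle\tau\rangle$ are pairwise disjoint. Apply the inductive hypothesis to $F'$, $w'$, and $B$ to get $\sigma'$, and define
\[\sigma(x)=\tau,\qquad\sigma(y)=\prod_{|i|\le n}\tau^{-i}\sigma'(y_i)\tau^i\quad\text{for }y\ne x.\]
If the $\sigma'(y_i)$ are taken close enough to $\id$, then each $\sigma(y)$ is $\varepsilon$-close to $\id$. Also, $\sigma(x^iyx^{-i})$ preserves $B$ and acts there as $\sigma'(y_i)$. So $\sigma(w)$ acts on $B$ as $\sigma'(w')\ne\id$.

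It remains to check ellipticity. As $\tau^N$ is the identity on $D'$, each $g\in\sigma(F)$ has the form $\tau^j\prod_{i=0}^{N-1}\tau^is_i\tau^{-i}$ with $s_i\in\sigma'(F')$. Let $p$ be a fixed point of $g$. If $p$ lies in none of the discs $\tau^iB$, then $g=\tau^j$ near $p$. If $p\in\tau^iB$, then $N$ divides $j$, and $g=\tau^is_i\tau^{-i}$ near $p$. In neither case is $p$ hyperbolic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.example}]
Let $w_1,w_2,\ldots$ list the nontrivial elements of the free group $F$ on two generators. Choose pairwise disjoint round discs $D_1,D_2,\ldots$ in a compact subset of an area-preserving chart of $S^2$. Apply Lemma~\ref{lem.word} to $w_n$ and $D_n$, with $k=n$ and $\varepsilon=2^{-n}$, to get $\sigma_n$. Let $F$ act by $\sigma_n$ on $D_n$ and trivially elsewhere.

In the chart, a generator $x$ acts as $\id+\sum_n(\sigma_n(x)-\id)$, and this series converges in every $C^k$ norm. So $x$ acts as a smooth bijection whose derivative is the identity at each point outside $\bigcup_nD_n$. It follows that $F$ acts by elements of $\cD$ and that the image is elliptic. The action is faithful because $\sigma_n(w_n)\ne\id$. Finally, $F$ fixes a nonempty open set pointwise, so it is not topologically conjugate to a group of rotations.
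\end{proof}

\end{document}
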